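# The moduli spaces of (1,15)-, (1,24)-, (1,30)- and (1,36)-polarized abelian surfaces are rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gritsenko proved in 1994 that the moduli space $\mathcal A_t$ of $(1,t)$-polarized complex abelian surfaces is not unirational, with at most twenty exceptions. Sixteen of these are known to be unirational. We prove that the other four, $t=15,24,30,36$, are rational. This completes the classification of the unirational $\mathcal A_t$.

## 1. Introduction

Put
$$\mathcal E=\{1,\dots,12,\ 14,15,16,18,20,24,30,36\}.$$
Gritsenko [Gr] proved that a smooth projective model of $\mathcal A_t$ has $p_g>0$ if $t\notin\mathcal E$. In the other direction, $\mathcal A_t$ is unirational for $t\le 12$ and $t=14,16,18,20$. This is due to Gross and Popescu [GP1, GP2, GP3], together with earlier work for small $t$ surveyed in [GP1].

The values $15,24,30,36$ were left open; see [GH, Example 2.5] and the introduction of [GP3]. To my knowledge, even the Kodaira dimension of these four threefolds was unknown.

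**Theorem.** *For $t=15,24,30,36$, the variety $\mathcal A_t$ is rational.*

**Corollary.** *For $t\ge1$ the following are equivalent: $\mathcal A_t$ is unirational; a smooth projective model is rationally connected; such a model has $p_g=0$; $t\in\mathcal E$.*

The corollary follows from the theorem and the results just quoted. Paramodular cusp forms of small level have been determined by computer [BPY], so I do not claim the vanishing of $p_g$ as new.

**Method.** Following Clingher, Malmendier and Williams [CMW], we use the Weierstrass coefficients of an elliptic K3 surface as coordinates on an orthogonal modular variety. They also reach smaller period lattices by perfect-square conditions on the coefficients, and character covers by square roots of discriminants. Elkies and Kumar [EK] used a related strategy for Hilbert modular surfaces.

We work inside two families, which also appear in the lattice chain in [CMW]: fibrations with a 2-torsion section, and quadratic base changes of rational elliptic surfaces. The space $\mathcal A_t$ is the determinant-character cover of a moduli space of K3 surfaces of Picard rank 17. We compute this cover exactly and show that it is birational to a conic bundle with a section. No computer calculation is used.

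**Conventions.** For a field $K\supset\mathbb C$, the symbol $\equiv$ means equality in $K^*/K^{*2}$. Binary forms are in $u,v$, and $w=u+v$. The zeros of $u,v,w$ are $p_u=(0,1)$, $p_v=(1,0)$, $p_w=(1,-1)$. We use three elementary facts.

* **(D1)** The discriminant of $c_nz^n+\dots+c_0$ lies in the ideal $(c_0,c_1^2)$.
* **(D2)** It vanishes to order at least 2 at a polynomial with a triple root or two multiple roots.
* **(D3)** Let the binary forms $p_\epsilon,q_\epsilon$ depend polynomially on $\epsilon$, with $\deg q_\epsilon=2\deg p_\epsilon$. If $p_0$ is squarefree and prime to $q_0$, then $p_\epsilon^2-\epsilon q_\epsilon$ is squarefree for small $\epsilon\ne0$.

## 2. From a Weierstrass equation to $\mathcal A_t$

### 2.1 The double cover

Let $t>1$ and $L_t=U^{2}\oplus\langle-2t\rangle$. Let $\Omega$ be a component of its period domain. Let $\widetilde O^+$ be the group of isometries preserving $\Omega$ and acting trivially on $L_t^*/L_t$, and let $\widetilde{SO}^+$ be its determinant-one subgroup.

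**Lemma 1.** $\mathcal A_t\cong\widetilde{SO}^+\backslash\Omega$.

*Proof.* This is known, but [GH, Proposition 1.2] states it only for squarefree $t$, so we include the argument.

By [GH, §1], the paramodular group is the stabilizer in $GL_4(\mathbb Z)$ of $\omega=e_1\wedge e_3+t\,e_2\wedge e_4$. Up to sign, $L_t=\omega^\perp\subset\wedge^2\mathbb Z^4$. The map $\wedge^2$ sends the paramodular group into $\widetilde{SO}^+$, compatibly with an isomorphism $\mathbb H_2\cong\Omega$. We must show that it is onto.

An element of $\widetilde{SO}^+$ extends to an isometry of $\wedge^2\mathbb Z^4$ fixing $\omega$. This isometry is $\wedge^2 g$ for a real symplectic $g$. Then $g$ preserves the set of rational planes, hence that of rational lines. So $g=cg_0$ with $c\in\mathbb R$ and $g_0$ a primitive integral matrix. The elementary divisors of $g_0$ satisfy $c^2d_id_j=1$ for all $i<j$. Hence all $d_i=1$ and $c=\pm1$. ∎

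Put $\mathcal F_t=\widetilde O^+\backslash\Omega$. The group $\widetilde O^+$ contains reflections but not $-1$. So $\mathcal A_t\to\mathcal F_t$ has degree two.

### 2.2 A criterion

We use the standard theory of elliptic surfaces [SS]. Let $K$ be the function field of a threefold $\mathcal B$. Let $Y\to\mathbb P^1_K$ be an elliptic K3 surface with zero section $O$ and at least one multiplicative fibre. Assume that all components of reducible fibres are defined over $K$, and let $G$ be a group of sections defined over $K$. Shrinking $\mathcal B$, we get a smooth family $(Y_b)$ with constant fibre types.

Let $M$ be the lattice spanned by $G$ and the fibre components. Write $M=U\oplus W(-1)$, where $U$ is spanned by $O$ and the fibre class. Let $R\subset W$ be the root lattice of the fibres. Then
$$W_{\mathbb Q}=R_{\mathbb Q}\perp G_{\mathbb Q},$$
with the height pairing on $G_{\mathbb Q}$.

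A section $P$ projects to $\omega(P)+P\in W$, where $\omega(P)\in R^*$ is the sum of the fundamental weights of the non-identity components that $P$ meets. These vectors, for generators $P$ of $G$, generate $W$ together with $R$. We have
$$\langle P,P\rangle=4+2\,P\cdot O-\omega(P)^2,\qquad \det W=\frac{\det R\cdot\det(G/G_{\rm tors})}{|G_{\rm tors}|^2}.$$
For $A_{n-1}$, $(\omega_i,\omega_j)=\min(i,j)-ij/n$. For $D_4$, the three relevant weights $\nu_i$ have norm $1$ and mutual products $1/2$.

Consider three conditions.

* **(L)** $M$ has rank 17, $\det W=2t$, and some $\xi\in W^*$ has $\xi^2=2-\frac1{2t}$.
* **(P)** $M$ is primitive in $H^2(Y_b,\mathbb Z)$.
* **(I)** If an isomorphism $Y_b\cong Y_{b'}$ induces the identity on $M$, then $b=b'$.

**Proposition 2.** *Under (L), (P) and (I), we have $\mathbb C(\mathcal A_t)\cong K(\sqrt{\mathfrak d})$, where $\mathfrak d\in K^*/K^{*2}$ defines the determinant of the monodromy on $H^2(Y_b)$. Moreover $\mathfrak d\not\equiv1$.*

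*Proof.* If $n\xi\in W$, then $n\xi^2\in\mathbb Z$, so $2t\mid n$. Hence $\xi$ generates $W^*/W$. By (P), $M^\perp$ has the signature and discriminant form of $L_t$. Thus $M^\perp\cong L_t$ by [Ni, Corollary 1.13.3].

Monodromy fixes $M$, so it acts on $L_t$ through $\widetilde O^+$. We obtain a period map $\mathcal B\to\mathcal F_t$, which is algebraic by Borel's theorem.

If $b,b'$ have the same image, there is a Hodge isometry $H^2(Y_b)\to H^2(Y_{b'})$ that is the identity on $M$. Since $M$ contains $O$ and all fibre components, it contains a class that is ample on every $Y_b$, after shrinking $\mathcal B$. The Torelli theorem and (I) give $b=b'$.

An injective morphism between irreducible complex threefolds is birational. By Lemma 1, the cover $\mathcal A_t\to\mathcal F_t$ pulls back generically to the cover defined by the determinant of the monodromy. It is nontrivial because $\mathcal A_t$ is irreducible. ∎

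Write $\eta$ for the component of $\xi$ in $G_{\mathbb Q}$.

**Lemma 3.** *Assume (L). If (P) fails, there are a prime $p$ with $p^2\mid t$ and a section outside $G$ whose image in $\mathrm{MW}(Y_b)\otimes\mathbb Q$ is $(2t/p)\eta$. In particular, (P) holds if $t$ is squarefree.*

*Proof.* If (P) fails, $\mathrm{NS}(Y_b)$ contains an overlattice of $M$ of prime index $p$. It is generated over $M$ by $(2t/p)\xi$. This vector has even norm, so $p^2\mid t$. Take its image in the Mordell–Weil group. ∎

### 2.3 The determinant character

Let $S\subset\mathbb P^1(\overline K)$ be the set of points with multiplicative fibre. Let $\operatorname{disc}S\in K^*/K^{*2}$ define the sign of the Galois action on $S$. Choose $c_s\in K(s)^*$, Galois-equivariantly, so that $K(s)(\sqrt{c_s})$ is the field of definition of the two branches at the node of the Weierstrass fibre over $s$.

**Proposition 4.** $\mathfrak d\equiv\operatorname{disc}S\cdot\prod_{s\in S}c_s$.

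This is a geometric form of the product formula for root numbers. We give a direct proof.

*Proof.* Let $j:X\hookrightarrow\mathbb P^1$ be the locus of smooth fibres of $Y_b$. Let $V$ be the local system of their first rational cohomology groups. It has no invariants or coinvariants, since the $j$-invariant is nonconstant.

The orthogonal complement in $H^2(Y_b,\mathbb Q)$ of $O$ and the fibre components is $H^1(\mathbb P^1,j_*V)$. With $\tau_s$ the local monodromy, there is a $\pi_1(\mathcal B)$-equivariant exact sequence
$$0\to H^1(\mathbb P^1,j_*V)\to H^1(X,V)\to\bigoplus_{s\in S}V/(\tau_s-1)V\to0 .$$
Additive fibres contribute nothing to the last term.

We claim that the determinant on $H^1(X,V)$ is trivial. A loop in $\mathcal B$ acts by an automorphism of the free group $\pi=\pi_1(X)$ together with a compatible element of $SL(V)$. A free basis of $\pi$ identifies the cocycle space $Z^1(\pi,V)$ with $V^n$, and so gives it a volume form.

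A Nielsen move changes this identification by an exchange of two blocks, by a block-unipotent map, or by $-x^{-1}$ on one block, where $x\in\pi$. Each has determinant 1, because $\dim V=2$ and $\pi$ acts through $SL(V)$. So the volume form is independent of the basis and is preserved by monodromy. The coboundaries form a copy of $V$, on which the determinant is also 1. This proves the claim.

The line $V/(\tau_s-1)V$ is dual to the line spanned by the vanishing cycle. The two orientations of that cycle correspond to the two branches of the node. So the last term of the sequence is the signed permutation representation on the symbols $\pm\sqrt{c_s}$. Its determinant is the sign on $S$ times the character of $\prod_s\sqrt{c_s}$. ∎

### 2.4 Two rationality criteria

**Lemma 5.**

(a) *Let $Q\in k[z]$ have degree at most 2 and not be a square. If $Q$ takes a nonzero square value at a point of $k$, then $k(z,\sqrt Q)$ is rational over $k$.*

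(b) *Let $\Delta$ be a nonsquare sextic form on $\mathbb P^3$, singular along a twisted cubic $Z$. If its restriction to some plane is a nonzero square, then the double cover defined by $\sqrt\Delta$ is rational.*

*Proof.* (a) The hypotheses rule out that $Q$ is a constant times a square. So $y^2=Q(z)$ is a smooth conic with a $k$-point.

(b) A general point of $\mathbb P^3$ lies on a unique secant of $Z$. Hence $\mathbb C(\mathbb P^3)$ is the function field of the generic secant, a line over the rational field $k=\mathbb C(\operatorname{Sym}^2Z)$. On this line $\Delta=q^2Q$, where $q$ cuts out the two points of $Z$ and $Q$ is quadratic. The line meets the given plane in a $k$-point, which is a generic point of the plane. There $Q$ is a nonzero square. Apply (a). ∎

## 3. Fibrations with a 2-torsion section

For $t=15,24,36$ we use
$$y^2=x(x^2+ax+b),\qquad\deg a=4,\quad\deg b=8,\qquad T=(0,0).$$
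A presentation
$$a=h^2-f-g,\qquad b=fg \tag{1}$$
gives the section $(f,fh)$. The discriminant is $16b^2(a^2-4b)$, and Tate's algorithm gives the following.

* A zero $s$ of $b$ of order $n$ with $a(s)\neq0$ gives a fibre $I_{2n}$, with $c_s=a(s)$. Its components are defined over $K$ if $s$ is, and either $n=1$ or $a(s)$ is a square. A section with $\operatorname{ord}_sx=k\ge0$ meets component $\pm\min(k,n)$.
* A simple zero $s$ of $a^2-4b$ with $b(s)\ne0$ gives $I_1$, and again we may take $c_s=a(s)$.
* If $a=wa'$ and $b=w^2b'$, with $b'(a'^2-4b')$ nonzero at $p_w$, the fibre there is $I_0^*$. Its simple non-identity components correspond to the roots $x/w$ of $X(X^2+a'X+b')$ at $p_w$. If $w$ divides $f,g,h$, these roots are $0,f/w,g/w$, so all components are defined over $K$.

Let $\Sigma$ be the form cutting out the $I_1$ fibres. Since $a$ has even degree, they contribute $\operatorname{disc}\Sigma\cdot\operatorname{Res}(\Sigma,a)$ to $\mathfrak d$.

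In all three families there are reducible fibres at $p_u,p_v,p_w$. So an isomorphism as in (I) is the identity on the base and has the form $(x,y)\mapsto(\lambda^2x,\lambda^3y)$ with $\lambda\in\mathbb C^*$. For each section $(f,fh)\in G$ it sends
$$(h,f,g)\mapsto(\lambda h,\lambda^2f,\lambda^2g).\tag{2}$$

**Lemma 6.** *If the reducible fibres are $I_6,I_6,I_4$ or $I_6,I_4,I_2,I_0^*$, of the kinds just described, then every section $P\ne O,T$ has height at least $1/2$.*

*Proof.* In both cases $\omega(P)^2\le4$, which settles the case $P\cdot O>0$. Otherwise $x(P)$ is a nonzero quartic form. A zero of order $k$ contributes at most $5k/6$ to $\omega(P)^2$ at a multiplicative fibre, and at most $5k/6+1/6$ at $I_0^*$. So $\omega(P)^2\le7/2$. ∎

## 4. The case $t=15$

The parameters are $(\alpha:\beta:\gamma:\delta)\in\mathbb P^3$; set $\alpha=1$ to work over $K$. In (1) take
$$h=w(\alpha u+\beta v),\qquad f=\alpha\gamma\,u^2vw,\qquad g=\beta\delta\,uv^2w .$$
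Then $\Sigma=a'^2-4\alpha\beta\gamma\delta\,u^3v^3$. It is squarefree, since at $(1,1,3,3)$ it equals $u^6-34u^3v^3+v^6$. Also
$$a(p_u)=\beta^2,\qquad a(p_v)=\alpha^2,\qquad\Sigma(p_w)=(\alpha\gamma+\beta\delta)^2 .$$
So the fibres at $p_u,p_v,p_w$ are $I_6,I_6,I_0^*$, with all components defined over $K$.

**The conditions.** Let $P=(f,fh)$ and $G=\langle T,P\rangle$. With suitable labelling,
$$\omega(T)=(\omega_3,\omega_3,\nu_1),\qquad\omega(P)=(\omega_2,\omega_1,\nu_2).$$
Thus $P$ has height $5/6$, and $\det W=144\cdot\frac56\cdot\frac14=30$. The vector
$$\xi=(\omega_1,0,\nu_2)+\tfrac25P$$
has products $1,2$ with the projections of $T,P$, and $\xi^2=59/30$. This proves (L). Lemma 3 gives (P). By (2), an isomorphism as in (I) multiplies all four parameters by $\lambda$, which gives (I).

**The double cover.** Up to constants,
$$\operatorname{Res}(\Sigma,a)=\Sigma(p_w)\operatorname{Res}(b',a')=\Sigma(p_w)(\alpha\beta\gamma\delta)^3\alpha^6\beta^6.$$
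Hence $\mathfrak d\equiv\alpha\beta\gamma\delta\cdot\operatorname{disc}\Sigma$.

Let $d^2=\alpha\gamma$ and $e^2=\beta\delta$. Parametrize the conic $X_0^2=X_1^2+X_2^2$ by $(X_0,X_1,X_2)=(z^2+1,2z,z^2-1)$. Put $\Phi=X_0(\alpha X_1^2+\beta X_2^2)$ and
$$\begin{aligned}\Psi&=\Phi+X_1X_2(dX_1+eX_2)\\&=\beta z^6+2ez^5+(4\alpha-\beta+4d)z^4-4ez^3+(4\alpha-\beta-4d)z^2+2ez+\beta .\end{aligned}$$
For $(u,v)=(X_1^2,X_2^2)$ we have $\Sigma=\prod(\Phi\pm dX_1^2X_2\pm eX_1X_2^2)$. Changing the signs of $X_1,X_2$ shows that every root of $\Sigma$ comes from a root of $\Psi$. So the two sets of six roots are in bijection.

View $\Psi$ as a product of linear forms $l_1,\dots,l_6$. Then $\sqrt{\operatorname{disc}\Psi}=\prod_{i<j}\det(l_i,l_j)$. Changing the sign of $d$ or $e$ amounts to the substitution $z\mapsto1/z$ or $z\mapsto-z$, respectively. Each has determinant $-1$ and fixes $(u:v)$.

There are 15 factors in the product. So a Galois element multiplies $\sqrt{\operatorname{disc}\Psi}$ by its sign on the roots of $\Sigma$ times its sign on $de$. Since $(de)^2=\alpha\beta\gamma\delta$, we get
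$$\mathfrak d\equiv\operatorname{disc}\Psi .$$

This discriminant is even in $d$ and in $e$, so it is a form of degree 10 in $\alpha,\beta,\gamma,\delta$. Applying (D1) at both ends, the discriminant of a sextic lies in
$$(c_0,c_1^2)\cap(c_6,c_5^2)=(c_0,c_1^2)(c_6,c_5^2).$$
Thus $\operatorname{disc}\Psi\in(\beta,e^2)^2$, and it is divisible by $\beta^2$. By the symmetry $X_1\leftrightarrow X_2$ it is also divisible by $\alpha^2$. Therefore $\operatorname{disc}\Psi=\alpha^2\beta^2\Delta$ for a sextic form $\Delta\equiv\mathfrak d$.

**A plane on which $\Delta$ is a square.** For $\gamma=0$ we have $\Psi=z^3\phi(z+1/z)$, where
$$\phi(y)=\beta y^3+2ey^2+4(\alpha-\beta)y-8e.$$
Then $\operatorname{disc}\Psi=\pm\phi(2)\phi(-2)(\operatorname{disc}\phi)^2$, and $\phi(\pm2)=\pm8\alpha$. Moreover $\operatorname{disc}\phi$ is nonzero and even in $e$. So $\Delta|_{\gamma=0}$ is a nonzero square.

**A singular twisted cubic.** Suppose $\alpha\beta(\gamma+\delta)(\alpha\gamma+\beta\delta)\neq0$. Then $\Phi$ and $X_1X_2(dX_1+eX_2)$ have no common zero on the conic. So $s=X_1/X_2$ identifies the roots of $\Psi$, with multiplicities, with those of
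$$(s^2+1)(\alpha s^2+\beta)^2-s^2(ds+e)^2.\tag{3}$$
Consider the twisted cubic
$$(\alpha,\beta,\gamma,\delta)=\bigl(1,\ \theta^3,\ (2\theta+1)^3,\ (\theta+2)^3\bigr).$$
Choose $\mu$ with $\mu^2=\theta(2\theta+1)(\theta+2)$ and $\mu^3=de$. Then (3) equals
$$s^6+3(\theta^2-\mu^2)(s^4+\theta^2s^2)-2\mu^3s^3+\theta^6=(s^2+\mu s+\theta^2)^2(s^2-2\mu s+\theta^2).$$
For general $\theta$ there are two double roots, and $(\alpha,\beta,d,e)$ are local coordinates on the affine parameter space. By (D2), $\Delta$ is singular along the cubic.

By Proposition 2 and Lemma 5(b), **$\mathcal A_{15}$ is rational.**

## 5. The case $t=24$

The parameters are again $(\alpha:\beta:\gamma:\delta)\in\mathbb P^3$; now set $\gamma=1$ to work over $K$. Put
$$A=4\alpha uw,\quad B=4\beta vw,\quad C=\gamma u^2,\quad D=\delta v^2,$$
$$a=(A+B-C-D)^2-4AB-4CD,\qquad b=16ABCD .$$
Both $a$ and $b$ are symmetric in $A,B,C,D$. The values of $a$ at $p_u,p_v,p_w$ are $(4\beta-\delta)^2$, $(4\alpha-\gamma)^2$, $(\gamma-\delta)^2$. So the fibres there are $I_6,I_6,I_4$, with all components defined over $K$.

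By (D3) with $\epsilon=\alpha$, the form $a|_{\delta=0}=(A+B-C)^2-4AB$ is squarefree. By (D3) with $\epsilon=\delta$, so is $\Sigma=a^2-4b$.

**The conditions.** By symmetry, (1) gives sections $P_1,P_2,P_3$ with
$$(f,h)=(4AC,\ A+C-B-D),\quad(4AB,\ A+B-C-D),\quad(4AD,\ A+D-B-C).$$
Their $x$-coordinates are multiples of $u^3w$, $uvw^2$, $uv^2w$. Their heights are therefore $7/4$, $4/3$, $13/12$.

The function $y-x\bigl(A-B-C-D+x/(2A)\bigr)$ has a pole of order four at $O$ and vanishes at $T,P_1,P_2,P_3$. Hence $T+P_1+P_2+P_3=O$, and so $\langle P_1,P_2\rangle=-1$.

Let $G=\langle T,P_1,P_2\rangle$. Then $\det W=144\cdot\frac43\cdot\frac14=48$. Label the components so that
$$\omega(T)=(\omega_3,\omega_3,\omega_2),\quad\omega(P_1)=(\omega_3,0,\omega_1),\quad\omega(P_2)=(\omega_1,\omega_1,\omega_2).$$
The vector
$$\xi=(\omega_1,0,\omega_1)+\tfrac14P_1+\tfrac{11}{16}P_2$$
has products $1,1,2$ with the projections of $T,P_1,P_2$, and $\xi^2=95/48$. This proves (L).

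If (P) failed, Lemma 3 would give a section with image $6P_1+\frac{33}2P_2$. Subtracting an element of $G$ gives one with image $\frac12P_2$, of height $1/3$. This contradicts Lemma 6.

The three forms $h$ determine $A-D$ and $B-C$, hence all four parameters. So (2) gives (I).

**The double cover.** Here $\operatorname{Res}(\Sigma,a)\equiv\operatorname{Res}(b,a)\equiv1$, so $\mathfrak d\equiv\operatorname{disc}\Sigma$.

Write $\gamma=c^2$ and $\delta=d^2$, with $c=1$ when working over $K$. Over $K(d)$ we have $\Sigma=\Sigma_d\Sigma_{-d}$, where
$$\Sigma_d=\bigl((cu+dv)^2-A-B\bigr)^2-4AB .$$
The resultant of these two conjugate quartics is symmetric in them, so it lies in $K$. Hence $\mathfrak d\equiv\operatorname{disc}\Sigma_d\cdot\operatorname{disc}\Sigma_{-d}$.

Consider the conics
$$Q_1=\alpha X_1^2+\beta X_2^2-X_0^2,\qquad Q_2=c\alpha X_1^2+d\beta X_2^2+2X_0(\alpha X_1+\beta X_2).$$
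On $Q_1=0$, put $(u,v)=(\alpha X_1^2,\beta X_2^2)$. Then
$$\Sigma_d=\prod(cu+dv\pm2\alpha X_0X_1\pm2\beta X_0X_2).$$
So the four roots of $\Sigma_d$ correspond to the four points of $Q_1=Q_2=0$, Galois-equivariantly over $K(d)$. The three pairings of these points correspond to the roots of $\det(Q_2+\lambda Q_1)=-\alpha\beta\chi_d(\lambda)$, where
$$\chi_d(\lambda)=\lambda(\lambda+c)(\lambda+d)+\alpha(\lambda+d)+\beta(\lambda+c).$$
The homomorphism $S_4\to S_3$ preserves signs. Thus $\operatorname{disc}\Sigma_d/\operatorname{disc}\chi_d$ is a square in $K(d)$. Taking norms gives
$$\mathfrak d\equiv\Delta:=\operatorname{disc}\chi_d\cdot\operatorname{disc}\chi_{-d}.$$

Give $c,d$ weight 1 and $\alpha,\beta$ weight 2. Then $\operatorname{disc}\chi_d$ has weight 6, and $\Delta$ is even in $c$ and in $d$. So $\Delta$ is a sextic form in $\alpha,\beta,\gamma,\delta$.

**Rationality.** On the plane $\delta=0$, $\Delta$ is the square of the nonzero polynomial $\operatorname{disc}\chi_0\in\mathbb C[\alpha,\beta,\gamma]$.

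Comparing values at $\lambda=-c$ and $\lambda=-d$ shows that $\chi_d=(\lambda+\frac{c+d}3)^3$ when
$$\alpha=\frac{(d-2c)^3}{27(d-c)},\qquad\beta=\frac{(2d-c)^3}{27(d-c)} .$$
By (D2), $\Delta$ is singular along the curve
$$(\alpha:\beta:\gamma:\delta)=\bigl((d-2c)^3:(2d-c)^3:27c^2(d-c):27d^2(d-c)\bigr).$$
Modulo the last two cubics, the first two reduce to $cd(4c-5d)$ and $cd(5c-4d)$. So the four are linearly independent, and the curve is a twisted cubic.

By Proposition 2 and Lemma 5(b), **$\mathcal A_{24}$ is rational.**

## 6. The case $t=36$

Let $K=\mathbb C(q,r,\rho)$ and
$$m=u+rv,\qquad n=qu+\rho rv,\qquad\ell=\rho(1-r)m-qrw .$$
Since $wn-\rho vm=u\bigl(qw-\rho(1-r)v\bigr)$, we have
$$m(wn-\rho vm)=u(quw-v\ell).\tag{4}$$
Define
$$\begin{aligned}h_1&=w(n-m),&f_1&=4\rho q\,u^2vw,&g_1&=4uvw\ell,\\ h_2&=w(n+m)-2\rho vm,&f_2&=4q\,u^2w^2,&g_2&=4\rho\,uv^2\ell .\end{aligned}$$
Then $f_1g_1=f_2g_2$. By (4),
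$$h_2^2-h_1^2=4u(w-\rho v)(quw-v\ell)=f_2+g_2-f_1-g_1.$$
So the two triples give the same $a,b$ in (1), and two sections $P_1,P_2$. Here $b=16\rho q\,u^3v^2w^2\ell$.

**The fibres.** Let $e^2=q$ and $d=1+e$. Put
$$I=m+eu=du+rv,\qquad J=n+m+2eu=d^2u+(1+\rho)rv .$$
By (4), $(h_2+2euw)^2-g_2=wC_e$, where $C_e=wJ^2-4\rho vI^2$. Hence
$$\Sigma=a'^2-4b'=C_eC_{-e}.$$

Substitute $(u,v)=(\rho\lambda^2/d^2-1,\,1)$. Then $d^2C_e=\rho(\lambda J-2dI)(\lambda J+2dI)$, and
$$\lambda J-2dI=\chi_e(\lambda):=(\rho\lambda^2-d^2)(\lambda-2)+r\bigl((1+\rho)\lambda-2d\bigr).$$
The cubic $\chi_e$ has distinct roots, as one sees at $r=0$. The forms $I,J$ are independent, so a root $\lambda$ is recovered from $(u:v)$ as $2dI/J$. Thus $C_e$ has three distinct roots, in Galois-equivariant bijection over $K(e)$ with those of $\chi_e$.

The same argument applies at $q=0$. There $a'=C_0$ is squarefree and prime to $uvm$, and $\ell$ is proportional to $m$. So over $K$ the form $a'$ is prime to $\ell$, and $\Sigma$ is squarefree by (D3). Finally,
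$$a(p_u)=(\rho-1)^2r^2,\qquad a(p_v)=(q-1)^2,$$
$$\ell(p_w)=\rho(1-r)^2,\qquad\Sigma(p_w)=16\rho^2\bigl((1-r)^2-q\bigr)^2 .$$
The fibres at the zeros of $u,v,\ell,w$ are therefore $I_6,I_4,I_2,I_0^*$, with all components defined over $K$.

**The conditions.** The line through $P_1,P_2$ has slope $(wh_2-\rho vh_1)/(w-\rho v)=w(n+m)$. By (4),
$$x(P_1+P_2)=w^2(n+m)^2-a-f_1-f_2=4\rho\,vwm^2 .$$
So $P_1$, $P_2$, $P_1+P_2$ have heights $11/12$, $5/3$, $9/4$, and $\langle P_1,P_2\rangle=-1/6$. For $G=\langle T,P_1,P_2\rangle$ we get $\det W=192\cdot\frac32\cdot\frac14=72$.

Since $P_1+P_2$ meets the identity component at $p_u$, we may label so that
$$\omega(T)=(\omega_3,\omega_2,\omega_1,\nu_1),\quad\omega(P_1)=(\omega_2,\omega_1,0,\nu_2),\quad\omega(P_2)=(\omega_4,0,0,\nu_1).$$
The vector
$$\xi=(\omega_1,0,0,\nu_2)+\tfrac7{18}P_1+\tfrac5{36}P_2$$
has products $1,2,1$ with the projections of $T,P_1,P_2$, and $\xi^2=143/72$. This proves (L).

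Suppose (P) fails. Apply Lemma 3 and subtract an element of $G$. For $p=2$ we get a torsion section outside $G$. For $p=3$ we get a section with image $\frac13(P_1+P_2)$, of height $1/4$. Both contradict Lemma 6.

For (I), use (2). The ratio $f_1/f_2=\rho v/w$ determines $\rho$. Then $h_2-h_1=2(u+rv)(w-\rho v)$ forces the scaling factor to be 1 and determines $r$. Finally $f_2$ determines $q$.

**The double cover.** By Proposition 4,
$$\mathfrak d\equiv\operatorname{disc}\Sigma\cdot\operatorname{Res}(\Sigma,a)\cdot\operatorname{Res}(\ell,a).$$
The values above give $\operatorname{Res}(\Sigma,a)\equiv\rho q\operatorname{Res}(\ell,a')$ and $\operatorname{Res}(\ell,a)\equiv\rho\operatorname{Res}(\ell,a')$. So $\mathfrak d\equiv q\operatorname{disc}\Sigma$.

The resultant of the cubics $C_e,C_{-e}$ is odd in $e$, so its square is $\equiv q$. Therefore
$$\mathfrak d\equiv\operatorname{disc}C_e\cdot\operatorname{disc}C_{-e}\equiv\operatorname{disc}\chi_e\cdot\operatorname{disc}\chi_{-e}.$$
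Write $\chi_e=\rho\lambda^3-2\rho\lambda^2+c_1\lambda+c_0$, with $c_1=(1+\rho)r-d^2$ and $c_0=2d(d-r)$. Then $\operatorname{disc}\chi_e=\rho\,\delta_e$, where
$$\delta_e=4\rho c_1^2-4c_1^3+32\rho^2c_0-27\rho c_0^2-36\rho c_0c_1 .$$
Hence $\mathfrak d\equiv\Delta:=\delta_e\delta_{-e}\in\mathbb C[q,r,\rho]$.

**Rationality.** Define $\kappa$ by $q=1-r+\kappa(\rho-1)$, and put $k=\mathbb C(r,\kappa)$. Then $K=k(\rho)$ and $\Delta\in k[\rho]$. As $\rho\to\infty$, both $c_0$ and $c_1$ are $O(\rho)$. So $\deg_\rho\Delta\le6$.

Using $d(d-2)=q-1$, we find
$$\chi_e(d)=\kappa d(\rho-1)^2,\qquad\chi_e'(d)=(\rho-1)(2\rho\kappa+d^2-r).$$
Apply (D1) to the expansion of $\chi_e$ at $\lambda=d$. It shows that $(\rho-1)^2$ divides $\operatorname{disc}\chi_e$ in $k[\rho][e]$. Taking norms gives
$$\Delta=(\rho-1)^4Q(\rho),\qquad\deg Q\le2 .$$

At $\rho_0=1+(r-1)/\kappa$ we have $q=0$, so $\Delta(\rho_0)=\delta_0^2$ with $\delta_0\in k$. This is nonzero, because $r,\rho_0$ are algebraically independent and $\chi_0$ generically has distinct roots. So $Q(\rho_0)$ is a nonzero square.

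By Proposition 2 and Lemma 5(a), **$\mathcal A_{36}$ is rational.**

## 7. The case $t=30$

We start from the rational elliptic surfaces with a section of height $1/30$, in the form given by Elkies [El]:
$$y^2+(1-\kappa z)xy+(\kappa-1)z(z-1)y=x^3-(\kappa-1)z\,x^2 .\tag{5}$$
The discriminant is $(\kappa-1)^4z^5(z-1)^2g(z)$, where
$$g(z)=\kappa^3z^2-(11\kappa^2-36\kappa+27)z+2-\kappa .$$
For generic $\kappa$ the fibres at $0,1,\infty$ are $I_5,I_2,I_3$, and there are two $I_1$ fibres at the roots $z_1,z_2$ of $g$.

The section $P=(0,0)$ passes through the nodes at $0,1,\infty$. Its height is $2-\frac12-\frac23-c$, where $c\in\{\frac45,\frac65\}$. Heights are nonnegative, so $c=\frac45$ and the height is $\frac1{30}$. In particular, $P$ generates each component group.

Let $K=\mathbb C(\kappa,p_0,p_1)$. Let $Y$ be the pullback of (5) to the conic
$$\zeta^2=q(z):=p_0^2(1-z)+p_1^2z+z(z-1).$$
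The six points over $0,1,\infty$ are $K$-rational. So the conic is $\mathbb P^1_K$, and $Y$ is a K3 surface with fibres $2I_5+2I_2+2I_3+4I_1$. Every component of a reducible fibre meets a multiple of $P$, so it is defined over $K$.

**The conditions.** Take $G=\mathbb ZP$. On $Y$ the height of $P$ is $1/15$, so $\det W=900/15=60$. Label the components so that $\omega(P)$ is $\omega_1$ in all six root lattices.

Let $\mu$ be $\omega_1$ in one fibre of each of the three reducible types, and zero in the other three. Then $\mu^2=(\mu,\omega(P))=59/30$. So $\xi=\mu+\frac12P$ has product $2$ with the projection of $P$, and $\xi^2=119/60$. This proves (L). Lemma 3 gives (P).

An isomorphism as in (I) preserves the six marked base points. It therefore preserves the functions $z$ and $\zeta$, hence $p_0$ and $p_1$. A Weierstrass equation with $P=(0,0)$, $a_4=a_6=0$ and $a_3\neq0$ is unique up to scaling. So the function $a_2/a_1^2=-(\kappa-1)z/(1-\kappa z)^2$ is preserved, and it determines $\kappa$. This proves (I).

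**The double cover.** Each $c_s$ of (5) occurs twice on $Y$, so $\prod c_s$ is a square. The Galois group fixes six points of $S$. Its sign on the other four points $(z_i,\pm\sqrt{q(z_i)})$ is the character of $\sqrt{q(z_1)q(z_2)}$. By Proposition 4,
$$\mathfrak d\equiv q(z_1)q(z_2).$$

**Rationality.** The quadratic equation in $\theta$
$$\frac{q(z_1)(z_2-\theta)^2-q(z_2)(z_1-\theta)^2}{z_1-z_2}=0\tag{6}$$
has coefficients in $K$ and discriminant $4q(z_1)q(z_2)$. By Proposition 2, $\mathbb C(\mathcal A_{30})\cong K(\theta)$. The element $\theta$ is transcendental over $\mathbb C(\kappa)$, because $q(z_1)/q(z_2)$ is.

Over $k=\mathbb C(\kappa,\theta)$, equation (6) has the form $b_0p_0^2+b_1p_1^2+b_2=0$. All three coefficients are nonzero, since $z_1,z_2\notin\{0,1\}$. So it is a smooth conic. It has the $k$-point $(p_0,p_1)=(\theta,1-\theta)$, at which $q=(z-\theta)^2$.

Hence **$\mathcal A_{30}$ is rational.** This completes the proof of the theorem. ∎
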